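\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\setlist[enumerate]{label=\textup{\roman*)},leftmargin=*}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Comp}{\mathbb K}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Cred}{\mathrm C^*_{\mathrm r}}
\newcommand{\KK}{\mathrm K}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\inverse}{^{-1}}
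\newcommand{\inpro}[2]{\langle #1,#2\rangle}

\title{Exact correspondence functors and reduced K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Topological correspondences act on full groupoid $\Cst$-algebras, and one may ask how far these completions can be shrunk. For crossed products by a group, the smallest completion that is exact and respects Morita equivalence is the one used by Baum, Guentner and Willett to reformulate the Baum--Connes conjecture. They asked whether its group algebra is always the reduced one. We show that it is not, and that K-theory sees the difference. We construct a finitely generated group whose reduced $\Cst$-algebra contains a projection whose class lifts to the group algebra of no exact, Morita compatible crossed-product functor. In particular, the minimal exact crossed product is not Morita compatible.
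\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A topological correspondence between two locally compact groupoids with Haar systems is a bispace with a proper right action and a suitable family of measures. Holkar shows in~\cite{Holkar1} that it induces a $\Cst$-correspondence between the \emph{full} groupoid $\Cst$-algebras. He shows in~\cite{Holkar2} that, for Hausdorff and second countable bispaces, this construction respects composition. Two basic examples are equivalences and restrictions to closed invariant subsets. On full $\Cst$-algebras they give Morita equivalences and short exact sequences. The reduced $\Cst$-algebras keep the first property and lose the second~\cite{HLS}. How small can the completions be if both are to be kept?

For crossed products by a fixed group $G$, this question has a precise form. Baum, Guentner and Willett~\cite{BGW} prove that there is a smallest crossed-product functor which is exact and Morita compatible. They reformulate the Baum--Connes conjecture with it, so as to avoid the counterexamples with coefficients in~\cite{HLS}. On separable algebras it is also the smallest exact functor that is functorial for equivariant correspondences~\cite{BEW1}. Write $\Cst_{\mathrm{BGW}}(G)$ for its value on $\C$. It is asked in~\cite[Section~8]{BGW} whether
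\[
\Cst_{\mathrm{BGW}}(G)=\Cred(G)
\]
for every $G$. If so, the old and the new conjectures would be the same statement for trivial coefficients. The equality holds for exact groups. Buss, Echterhoff and Willett published a proof for all groups in~\cite{BEW2}, by arguing that the minimal exact functor is automatically Morita compatible. They later withdrew that step in an erratum, which reopened both assertions.

We disprove both. Our main result, Theorem~\ref{thm:main}, gives a finitely generated group $G$ and a projection $p\in\Cred(G)$ with the following property: \emph{for every exact, Morita compatible crossed-product functor $\mu$, no non-zero multiple of $[p]$ lies in the image of}
\[
\KK_0(\Cst_\mu(G))\longrightarrow \KK_0(\Cred(G)).
\]

The obstruction comes from a semicontinuity property. Suppose that $G_n$ are extensions of $G$ which agree with $G$ on larger and larger balls. Then the norm of $\Cst_\mu(G)$ dominates the upper limit of the norms of $\Cred(G_n)$ (Proposition~\ref{prop:semicont}). So a projection over $\Cst_\mu(G)$ gives projections over $\Cred(G_n)$ for all large $n$.

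To see how this can fail for $\Cred(G)$, consider a finite $d$-regular Ramanujan graph $X$ which is not bipartite. Its adjacency operator has no spectrum near $-d$. Multiply the matrix entries by $\e^{\pm\ii t}$, according to an orientation of the edges. At $t=\pi$ the number $-d$ is an isolated eigenvalue. On the way from $0$ to $\pi$, an eigenvalue has to cross the spectral gap. We arrange that $\Cred(G)$ sees a sequence of such graphs $X_n$ at $t=0$ and $t=\pi$ only, whereas $\Cred(G_n)$ sees $X_n$ for all $t$. The spectral projection $p$ at $-d$ then vanishes at $t=0$ but not at $t=\pi$. If its class lifted, we would get projections for all $t$. Their trace would be real analytic in $t$, constant near $0$, and different at $\pi$, which is absurd.

The work lies in producing the spectral gap inside a group algebra. We embed the graphs in a small cancellation group $\Gamma$, and let configurations of symbols on $\Gamma$ select subgraphs of the Cayley graph. If all configurations were allowed, one could remove a copy of $X_n$ vertex by vertex, and the gap would close. We therefore require that the symbols on every copy of $X_n$ form a word in a linear code of large distance. A copy is then selected either completely or only in small part. A decomposition of the Cayley graph (Proposition~\ref{prop:decomp}) controls the overlaps of the copies.
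\smallskip

Groups containing expanders are due to Gromov~\cite{Gromov2}, and we use the version of Osajda~\cite{Osajda}. The use of their spectral projections against exactness goes back to Higson, Lafforgue and Skandalis~\cite{HLS}. Selecting subgraphs by configurations, and imposing linear conditions on the configurations, are ideas from the work on the Atiyah problem; see Dicks and Schick~\cite{DS} and Austin~\cite{Austin}. Twisting by a cocycle with a bounded primitive is a device of Gromov~\cite{Gromov1}. Our treatment of geodesic bigons follows Strebel~\cite{Strebel}.

Theorem~\ref{thm:main} implies that $G$ violates the Baum--Connes conjecture without coefficients. As far as we remember, counterexamples to that conjecture were announced by OpenAI in 2026, one of them by means of a projection of irrational trace. We have not been able to consult those manuscripts. We claim no priority for the failure of the conjecture, and our construction of a spectral gap may overlap with theirs. Our contribution is the theorem on lifting, which does not follow from that failure. A class outside the image of the assembly map might well lift to $\Cst_{\mathrm{BGW}}(G)$, and it would then refute the reformulated conjecture too. We do not decide whether the reformulated conjecture holds for our group.
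\smallskip

The first section recalls crossed-product functors and small cancellation groups, and proves the geometric facts that we need. The second section constructs $G$ and $p$ and proves the main result. The third applies it to particular functors and explains it in terms of topological correspondences.

\section{Preliminaries}

\subsection{Revision}

Groups are countable and discrete unless stated otherwise. We write $\lambda$ for the left regular representation and $u_g$ for the canonical unitaries of a crossed product. Let $\Comp_G$ be the algebra of compact operators on $\ell^2(G)\otimes\ell^2(\N)$, with the action $\operatorname{Ad}\Lambda$, where $\Lambda=\lambda\otimes1$.

\begin{definition}[\cite{BGW}]
A \emph{crossed-product functor} $\mu$ for $G$ assigns to each $G$-$\Cst$-algebra $A$ a completion $A\rtimes_\mu G$ of the algebraic crossed product. The $\Cst$-norm is required to lie between the reduced and the full norm, and equivariant $*$-homomorphisms are required to extend to the completions. We put $\Cst_\mu(G)=\C\rtimes_\mu G$. The functor is
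\begin{enumerate}
\item \emph{exact} if it preserves short exact sequences;
\item \emph{Morita compatible} if, for every $A$, the map $(a\otimes k)u_g\mapsto au_g\otimes k\Lambda_g$ extends to an isomorphism $(A\otimes\Comp_G)\rtimes_\mu G\to(A\rtimes_\mu G)\otimes\Comp_G$.
\end{enumerate}
\end{definition}

We use two standard facts about a central subgroup of a group. The representations induced from its characters are weakly contained in the regular representation, and the regular representation is their direct integral.

Throughout, $d=1010$. Thus $d-1$ is a prime congruent to $1$ modulo $4$, and
\begin{equation}\label{eq:numbers}
\frac d4+4\sqrt d<\frac d2,\qquad \frac{10+2\sqrt d}{d}<\frac18 .
\end{equation}
Lubotzky, Phillips and Sarnak~\cite{LPS} construct finite, connected, simple, $d$-regular graphs $X_n$ with the following properties. The girth $g_n$ tends to infinity, the diameter is at most a constant times $g_n$, and all adjacency eigenvalues other than the simple eigenvalue $d$ lie in $[-2\sqrt d,2\sqrt d]$. These are their non-bipartite graphs. We write $|X|$ for the number of vertices of a graph $X$.

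\begin{lemma}\label{lem:mixing}
Let $U$ be a set of vertices of $X_n$, and let $A$ be the adjacency operator of $X_n$.
\begin{enumerate}
\item If $|U|\le|X_n|/4$ and $\xi\ge0$ is supported in $U$, then $\inpro{A\xi}{\xi}\le(d/4+2\sqrt d)\|\xi\|^2$.
\item If the subgraph induced on $U$ is a forest, then $|U|\le(2+2\sqrt d)|X_n|/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the projection onto the constants, so that $\|A-dP\|\le2\sqrt d$. For (i), use $\inpro{P\xi}{\xi}\le\|\xi\|^2|U|/|X_n|$. For (ii), take $\xi=1_U$ to get
\[
d|U|^2/|X_n|-2\sqrt d\,|U|\le\inpro{A\xi}{\xi}\le2|U|.\qedhere
\]
\end{proof}

We pass to a subsequence with $g_n\ge24$ to which Osajda's labelling theorem~\cite[Theorem~1]{Osajda} applies. It gives a finite set $S$ and a labelling of the oriented edges of $\bigsqcup_nX_n$ by letters in $S^\pm=S\sqcup S\inverse$ with these properties. Opposite edges carry inverse letters. The edges leaving a vertex carry distinct letters. If two different reduced paths have the same label, and one of them lies in $X_n$, then their length is less than $g_n/12$. Such a common label is called a \emph{piece}.

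Let $F$ be the free group on $S$, let $R$ be the normal closure of the labels of all closed paths in the graphs $X_n$, and put $\Gamma=F/R$. The Cayley graph $\Cay$ of $\Gamma$ has an edge $(x,s)$ from $x$ to $xs$ for each $x\in\Gamma$ and $s\in S^\pm$. The opposite edge is $(xs,s\inverse)$. Let $|x|$ be the distance from $x$ to $1$. The next theorem collects facts from graphical small cancellation theory.

\begin{theorem}[{\cite[Section~2]{Gruber}, \cite[Section~2]{GS}}]\label{thm:sc}\leavevmode
\begin{enumerate}
\item Every label-preserving map $X_n\to\Cay$ is an isometric embedding.
\item Every element of $R$ has a van Kampen diagram in which each face reads the label of a simple closed path in some $X_n$, and each interior arc reads a piece.
\item Take as relators the labels of a free basis of $\pi_1(X_n)$, for all $n$. The resulting presentation of $\Gamma$ is aspherical. Equivalently, $R/[R,R]$ is the free $\Z\Gamma$-module on these relators.
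\end{enumerate}
\end{theorem}

A \emph{copy} of $X_n$ is the image $Y$ of a label-preserving map $X_n\to\Cay$, and we put $g(Y)=g_n$. Such a map is determined by the image of one vertex. The bound on pieces therefore gives:
\begin{equation}\label{eq:overlap}
\parbox{0.85\textwidth}{distinct copies $Y$ and $Y'$ share no reduced path of length at least $\min\{g(Y),g(Y')\}/12$.}
\end{equation}
In particular, $Y\cap Y'$ is a forest. The same bound shows that a copy determines $n$ and the map, so we may identify it with $X_n$.

\subsection{Geometry and cohomology of the group $\Gamma$}

Let $D$ be a diagram as in Theorem~\ref{thm:sc}(ii) for a simple closed path in $\Cay$. Then $D$ is a disc. Suppose that it has more than one face. Suppress the vertices of degree two, and let $e(\Pi)$ and $i(\Pi)$ be the numbers of exterior and interior arcs in the boundary of a face $\Pi$. Euler's formula gives
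\begin{equation}\label{eq:euler}
\sum_\Pi\bigl(6-2e(\Pi)-i(\Pi)\bigr)=6+2\sum_v(\deg v-3)\ge6 .
\end{equation}
Only faces with $e(\Pi)=1$ can contribute positively. Indeed, if $e(\Pi)=0$, then $i(\Pi)>12$. Otherwise $i(\Pi)\ge e(\Pi)$, because the exterior arcs of a face are separated by interior ones.

\begin{lemma}\label{lem:bigon}
Let $\gamma$ and $\gamma'$ be geodesics in $\Cay$ with the same endpoints, which may be vertices or midpoints of edges. Suppose that they leave their initial point in different directions. Then some copy $Y$ contains initial segments of both $\gamma$ and $\gamma'$ of length at least $5g(Y)/12$.
\end{lemma}

\begin{proof}
Let $x$ be the initial point. Cut the geodesics at the first point $y$ where they meet again. They now form a simple closed path; let $D$ be a diagram for it. If $D$ has one face, then both geodesics lie in a copy $Y$ and have length at least $g(Y)/2$.

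Suppose that $D$ has more faces. Consider a face $\Pi$ with $e(\Pi)=1$ whose exterior arc contains neither $x$ nor $y$ in its interior. This arc is a geodesic, so it makes up at most half of $\partial\Pi$. Hence $i(\Pi)>6$, and $\Pi$ contributes negatively to~\eqref{eq:euler}. Thus at most two faces contribute positively, and each contributes at most $3$. It follows that $x$ and $y$ are interior to the exterior arcs of two different faces, each with $e=i=1$.

The boundary of the face at $x$ lies in a copy $Y$. It consists of initial segments of $\gamma$ and $\gamma'$, of lengths $l$ and $l'$, and of a piece of length $c<g(Y)/12$. We have $l+l'+c\ge g(Y)$. Also $|l-l'|\le c$, since $\gamma$ and $\gamma'$ are geodesics. So $l$ and $l'$ are at least $g(Y)/2-c$.
\end{proof}

The lemma shows that $\Cay$ has no loops or multiple edges. By Theorem~\ref{thm:sc}(i), every copy is therefore an induced subgraph.

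Call a vertex $v$ \emph{deep} in a copy $Y$ if some geodesic from $v$ to $1$ begins with a segment in $Y$ of length at least $g(Y)/6$. Let $Y^\circ\subseteq Y$ be the set of these vertices. If a vertex $v$ has exactly one neighbour $w$ with $|w|=|v|-1$, we call the edge between them the \emph{parent edge} of $v$.

\begin{proposition}\label{prop:decomp}\leavevmode
\begin{enumerate}
\item The sets $Y^\circ$ are pairwise disjoint.
\item Every edge of $\Cay$ is a parent edge, or lies in a copy $Y$ and has both ends in $Y^\circ$.
\item For every copy, $|Y\setminus Y^\circ|\le4|Y|/d$.
\item For distinct copies, $|Y\cap Y'|\le(2+2\sqrt d)|Y|/d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): Let $v$ be deep in $Y$ and $Y'$, by means of geodesics $\gamma$ and $\gamma'$. Assume that $g(Y)\le g(Y')$. If $\gamma$ and $\gamma'$ have a common initial segment of length at least $g(Y)/12$, then $Y=Y'$ by~\eqref{eq:overlap}. Otherwise they part earlier, at a vertex $w$. After $w$, the path $\gamma$ stays in $Y$ for at least $g(Y)/12$ steps, and $\gamma'$ stays in $Y'$ for at least $g(Y')/12$ steps. Lemma~\ref{lem:bigon} gives a copy $Y''$ in which both stay for at least $5g(Y'')/12$ steps after $w$. Now~\eqref{eq:overlap} gives $Y=Y''=Y'$.

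(ii): Let the edge join $v$ and $w$, with $|w|\le|v|$. If $|w|=|v|$, apply Lemma~\ref{lem:bigon} to geodesics from its midpoint to $1$ through $v$ and through $w$. If $|w|<|v|$ and the edge is not a parent edge, apply the lemma to two geodesics from $v$ to $1$, of which exactly one passes through $w$. In both cases we get a copy $Y$ containing the edge. Both ends are deep in $Y$, because $5g(Y)/12-1\ge g(Y)/6$.

(iii): At least $d|Y\setminus Y^\circ|/2$ edges of $Y$ have an end outside $Y^\circ$. At most $|Y|$ of them are parent edges. By (ii), each of the others lies in a copy $Y'\ne Y$ and has both ends in $Y'^\circ$. For a fixed $Y'$ these edges form a forest, so there are at most $|Y\cap Y'^\circ|$ of them. By (i), these numbers add up to at most $|Y|$. Hence $d|Y\setminus Y^\circ|/2\le2|Y|$.

(iv): Copies are induced subgraphs and $Y\cap Y'$ is a forest, so Lemma~\ref{lem:mixing}(ii) applies.
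\end{proof}

Let $\varepsilon\colon F\to\Z$ be the homomorphism which sends every $s\in S$ to $1$. If $w$ labels a path of length $l$, then $|\varepsilon(w)|\le l$ and $\varepsilon(w)\equiv l$ modulo $2$.

\begin{lemma}\label{lem:cocycle}
There are homomorphisms $\varphi_n\colon R\to\Z$, invariant under conjugation by $F$, with the following properties.
\begin{enumerate}
\item If $r$ labels a closed path in $X_k$, then $\varphi_n(r)=\varepsilon(r)$ for $k=n$, and $\varphi_n(r)=0$ for $k\ne n$.
\item For each $r\in R$, we have $\varphi_n(r)=0$ for all large $n$.
\item There is a bounded, antisymmetric, real function $\alpha_n$ on the oriented edges of $\Cay$ whose sum along any closed path with label $r$ is $\varphi_n(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:sc}(iii), we may prescribe $\varphi_n$ freely on the relators. This gives (i). An element of $R$ is a finite product of conjugates of relators and their inverses, which gives (ii).

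We claim that $|\varphi_n(r)|\le2l$ if $r$ labels a closed path of length $l$ in $\Cay$, and we use induction on $l$. A non-trivial closed path which is not simple is either a backtrack or splits into two shorter closed paths. So assume that the path is simple, and take a diagram for it. If there is one face, then $|\varphi_n(r)|\le l$. Otherwise~\eqref{eq:euler} gives a face $\Pi$ with $e(\Pi)=1$ and $i(\Pi)\le3$. Its exterior arc makes up more than three quarters of $\partial\Pi$. Replace this arc by the rest of $\partial\Pi$. The path becomes shorter by at least $|\partial\Pi|/2$, and the value of $\varphi_n$ changes by at most $|\partial\Pi|$. This proves the claim.

The group $R/[R,R]$ is the group of integral $1$-cycles of $\Cay$. Such a cycle $z$ is a sum of closed paths of total length $\|z\|_1$, so $|\varphi_n(z)|\le2\|z\|_1$. The linear extension of $\varphi_n$ satisfies the same bound on rational cycles, and hence on real ones. Extend it to all finite real $1$-chains by the Hahn--Banach theorem. Its values on the edges define $\alpha_n$.
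\end{proof}

\section{A projection which does not lift}

\subsection{Preparation for the construction}

The following proposition is the only place where exactness and Morita compatibility enter. We use the same letter for an element of a group ring and for its images in quotients.

\begin{proposition}\label{prop:semicont}
Let $G=E/N$, and let $N_n\subseteq N$ be normal subgroups of $E$ such that each element of $N$ lies in $N_n$ for all large $n$. Put $G_n=E/N_n$. If $\mu$ is an exact, Morita compatible crossed-product functor for $G$, then
\[
\limsup_{n\to\infty}\|x\|_{M_k(\Cred(G_n))}\le\|x\|_{M_k(\Cst_\mu(G))}\qquad\text{for all }x\in M_k(\C[E]).
\]
\end{proposition}

\begin{proof}
The case $k=1$ gives a $*$-homomorphism from $\Cst_\mu(G)$ to $\prod_n\Cred(G_n)/\bigoplus_n\Cred(G_n)$, and so implies the general case. Let $k=1$. Write $\bar w$ for the image in $G$ of $w\in E$.

For $h\in G$, let $1_h$ be the projection on $\ell^2(G_n)$ given by the preimage of $h$ in $G_n$. For $w\in E$, let $\rho(w)\delta_y=\delta_{yw\inverse}$. The operators $e^n_{h,w}=1_h\rho(w)$ satisfy
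\begin{equation}\label{eq:units}
e^n_{h,w}e^n_{h',w'}=\delta_{h\bar w,h'}\,e^n_{h,ww'},\qquad (e^n_{h,w})^*=e^n_{h\bar w,w\inverse}.
\end{equation}
Let $A_n$ be the $\Cst$-algebra they generate. Conjugation by the left translation by any lift of $g\in G$ sends $e^n_{h,w}$ to $e^n_{gh,w}$. This defines an action of $G$ on $A_n$.

Let $C\subseteq\prod_nA_n$ be generated by $I=\bigoplus_nA_n$ and the sequences $e_{h,w}=(e^n_{h,w})_n$. By the hypothesis on $N_n$, the class of $e_{h,w}$ modulo $I$ depends only on the pair $(h,h\bar w)$. By~\eqref{eq:units}, these classes form a system of non-zero matrix units. So $C/I$ is $\Comp(\ell^2(G))$, with the action $\operatorname{Ad}\lambda$. Tensoring with $\Comp=\Comp(\ell^2(\N))$ gives an equivariant exact sequence
\[
0\to I\otimes\Comp\to C\otimes\Comp\to\Comp_G\to0 .
\]

Fix a projection $q\in\Comp$ of rank one. By~\eqref{eq:units}, the formula $\psi(w)=(e_{1,w}\otimes q)u_{\bar w}$ defines a $*$-homomorphism from $\C[E]$ to the algebraic crossed product of $C\otimes\Comp$. Under the isomorphism $\Comp_G\rtimes_\mu G\simeq\Cst_\mu(G)\otimes\Comp_G$, the image of $\psi(x)$ is the tensor product of $x$ with a projection of rank one. So exactness gives
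\[
\|x\|_{\Cst_\mu(G)}=\inf_y\|\psi(x)+y\|_\mu\ge\inf_y\|\psi(x)+y\|_{\mathrm r},
\]
where $y$ runs through the algebraic crossed product of $I\otimes\Comp$. The $n$-th coordinate of such a $y$ tends to zero. Hence the right side is at least $\limsup_n\|\psi_n(x)\|$, where $\psi_n(x)\in(A_n\otimes\Comp)\rtimes_{\mathrm r}G$ is the $n$-th coordinate of $\psi(x)$.

Compose the conditional expectation onto $A_n\otimes\Comp$ with the vector state of $\delta_1\otimes\eta$, where $\eta$ is a unit vector in the range of $q$. This state sends $\psi_n(w)$ to $1$ if $w\in N_n$, and to $0$ otherwise. So it restricts to the canonical trace of $G_n$, and $\|\psi_n(x)\|\ge\|x\|_{\Cred(G_n)}$.
\end{proof}

Next we choose the codes. Let $\mathcal S$ be the set of subsets of $S^\pm$ with $d$ elements. Fix $m$ so large that
\begin{equation}\label{eq:m}
2^{6-m/8}\,|\mathcal S|^{1/4}\le\tfrac14 .
\end{equation}
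Put $V=\mathbb F_2^m$, and choose an injection $\iota\colon\mathcal S\to V\setminus\{0\}$. Call the elements of $\iota(\mathcal S)$ \emph{valid}. Let $V^{X_n}$ be the space of $V$-valued functions on the vertices of $X_n$. Define $\kappa_n\in V^{X_n}$ by letting $\kappa_n(v)$ be the image under $\iota$ of the set of labels of the edges leaving $v$.

\begin{lemma}\label{lem:code}
There is a linear subspace $C_n\subseteq V^{X_n}$ containing $\kappa_n$ such that:
\begin{enumerate}
\item every element of $C_n$ other than $\kappa_n$ has a valid value at no more than $|X_n|/4$ vertices;
\item the restriction map $C_n\to V^U$ is onto for every set $U$ of at most $|X_n|/8$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual argument with random linear codes. Put $M=|X_n|$ and $k=\lceil mM/8\rceil+M+2$. Let $C_n$ be spanned by $\kappa_n$ and by $k$ independent, uniformly distributed vectors $c_1,\dots,c_k$.

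If (ii) fails, then for some $U$ a non-zero functional on $V^U$ kills every $c_i$. The probability of this is at most $2^M2^{mM/8}2^{-k}\le1/4$.

The zero vector has no valid value. There are fewer than $2^{k+1}$ linear combinations of the spanning vectors which involve some $c_i$, and each is uniformly distributed. So (i) fails with probability at most
\[
2^{k+1}\,2^M\bigl(|\mathcal S|2^{-m}\bigr)^{M/4}\le\bigl(2^{6-m/8}|\mathcal S|^{1/4}\bigr)^M\le\tfrac14,
\]
by~\eqref{eq:m}. Hence some choice satisfies both conditions.
\end{proof}

For a copy $Y$ of $X_n$, let $C_Y\subseteq V^Y$ and $\kappa_Y\in C_Y$ correspond to $C_n$ and $\kappa_n$. Define
\[
\Sigma=\{\theta\in V^\Gamma:\theta|_Y\in C_Y\text{ for every copy }Y\}.
\]
This is a compact abelian group, on which $\Gamma$ acts by $(\gamma\theta)(x)=\theta(\gamma\inverse x)$. Each vertex is subject to infinitely many constraints, so we have to show that $\Sigma$ is large enough.

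\begin{proposition}\label{prop:extension}
For every copy $Y_0$, the restriction map $\Sigma\to C_{Y_0}$ is onto.
\end{proposition}

\begin{proof}
The group $V^\Gamma$ is the dual of the vector space $\bigoplus_\Gamma V^*$. Let $C_Y^\perp\subseteq\bigoplus_YV^*$ be the annihilator of $C_Y$. Then $\Sigma$ is the annihilator of $\sum_YC_Y^\perp$, and this sum is the annihilator of $\Sigma$. So it suffices to show that an element $f$ of the sum which is supported in $Y_0$ belongs to $C_{Y_0}^\perp$.

Write $f=f_0+\sum_{Y\in\mathcal Y}f_Y$. Here $f_0\in C_{Y_0}^\perp$, the set $\mathcal Y$ consists of finitely many copies different from $Y_0$, and $0\ne f_Y\in C_Y^\perp$. Let $W_Y$ be the support of $f_Y$. Lemma~\ref{lem:code}(ii) gives $|W_Y|>|Y|/8$.

A vertex outside $Y_0$ which lies in one of the sets $W_Y$ lies in at least two of them, since $f$ vanishes there. It is deep in at most one copy. So it fails to be deep for at least half of the $Y\in\mathcal Y$ such that $W_Y$ contains it. Therefore
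\[
\sum_{Y\in\mathcal Y}|W_Y|\le\sum_{Y\in\mathcal Y}\bigl(2|Y\setminus Y^\circ|+|Y\cap Y_0|\bigr)\le\frac{10+2\sqrt d}{d}\sum_{Y\in\mathcal Y}|Y|,
\]
by Proposition~\ref{prop:decomp}. In view of~\eqref{eq:numbers}, the set $\mathcal Y$ is empty.
\end{proof}

\subsection{The group and the projection}

Let $B$ be the discrete dual group of $\Sigma$. We identify $\C[B]$ with the algebra of locally constant functions on $\Sigma$. Put $E=B\rtimes F$, where $F$ acts through $\Gamma$. Since $B$ is a quotient of $\bigoplus_\Gamma V^*$, the group $E$ is finitely generated. The subgroup $R$ commutes with $B$ and is normal in $E$.

\begin{definition}\label{def:group}
Let $N=\{r\in R:\varphi_n(r)\text{ is even for all }n\}$ and $N_n=N\cap\ker\varphi_n$. Define
\[
G=E/N,\qquad G_n=E/N_n .
\]
\end{definition}

The maps $\varphi_n$ are invariant under conjugation. So $N$ and $N_n$ are normal in $E$, and the images of $R$ in $G$ and $G_n$ are central. By Lemma~\ref{lem:cocycle}(ii), these groups satisfy the hypothesis of Proposition~\ref{prop:semicont}.

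Let $\chi\colon R\to\T$ be a character which is invariant under conjugation. A \emph{connection with holonomy $\chi$} is a $\T$-valued function $\omega$ on the oriented edges of $\Cay$ with two properties. It takes inverse values on opposite edges, and its product along any closed path with label $r$ is $\chi(r)$. One exists: put $\omega=1$ on a spanning tree, and let $\chi$ determine the remaining values. For $\theta\in\Sigma$, define a representation of $E$ on $\ell^2(\Gamma)$ by
\[
(s\xi)(x)=\omega(x,s)\,\xi(xs),\qquad(f\xi)(x)=f(x\inverse\theta)\,\xi(x)\qquad(s\in S^\pm,\ f\in\C[B]).
\]
Let $\varrho_\omega$ be the direct integral of these representations over the Haar measure of $\Sigma$. It acts on $\mathcal H=L^2(\Sigma,\ell^2(\Gamma))$. The vector $\zeta=1\otimes\delta_1$ is cyclic, and its vector state is the extension of $\chi$ by zero to $E$. Thus $\varrho_\omega$ is the representation induced from $\chi$. The vector state is a trace on the closure of $\varrho_\omega(\C[E])$. It is faithful there, since a cyclic trace vector is separating.

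Each $\theta\in\Sigma$ selects a subgraph of $\Cay$. Put $S_\theta(x)=\iota\inverse(\theta(x))\subseteq S^\pm$ if $\theta(x)$ is valid, and $S_\theta(x)=\emptyset$ otherwise. The edge $(x,s)$ is \emph{selected} if $s\in S_\theta(x)$ and $s\inverse\in S_\theta(xs)$. This condition is symmetric, and every vertex meets at most $d$ selected edges. Let $f_s\in\C[B]$ be the indicator function of the set of those $\theta$ which select $(1,s)$. Then
\[
a=\sum_{s\in S^\pm}f_s\,s\in\C[E]
\]
is self-adjoint. In the fibre of $\varrho_\omega$ at $\theta$, it acts as the adjacency operator $a_\theta$ of the selected subgraph, with the phases $\omega$ on the edges.

\begin{proposition}\label{prop:gap}
Let $\omega$ be a connection whose holonomy $\chi$ is trivial on $N$.
\begin{enumerate}
\item The spectrum of $\varrho_\omega(a)$ is contained in $\{-d,d\}\cup[-d/2,d/2]$.
\item If $\chi=1$, then $-d$ is not in the spectrum.
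\item If $\chi=(-1)^{\varphi_n}$ for some $n$, then $-d$ is an eigenvalue.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\theta\in\Sigma$, and call a copy $Y$ \emph{lit} if $\theta|_Y=\kappa_Y$. The selected edges at the vertices of a lit copy are exactly the edges of that copy. So every lit copy is a connected component of the selected subgraph. The operator $a_\theta$ is the direct sum of one block for each lit copy and a remainder.

Let $Y$ be a lit copy of $X_k$. By Lemma~\ref{lem:cocycle}(i), the label of a closed path of even length in $Y$ lies in $N$. So there is a sign $c$ such that the holonomy of every closed path of length $l$ in $Y$ is $c^l$. The constant connection $c$ on $Y$ has the same holonomy. Hence a diagonal unitary conjugates the block of $Y$ to $c$ times the adjacency operator of $X_k$. Its spectrum contains $cd$ and lies in $\{cd\}\cup[-2\sqrt d,2\sqrt d]$.

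For the remainder, let $\xi$ be finitely supported and zero on all lit copies. Then
\[
|\inpro{a_\theta\xi}{\xi}|\le2\sum_{\{x,y\}\text{ selected}}|\xi(x)|\,|\xi(y)| .
\]
Every vertex has at most one parent edge and meets at most $d$ selected edges. By the Cauchy--Schwarz inequality, the parent edges contribute at most $2\sqrt d\,\|\xi\|^2$ to the right side. By Proposition~\ref{prop:decomp}(ii), every other contributing edge lies in a copy $Y$ which is not lit, and has both ends in $Y^\circ$. The values of $\theta$ at both ends are valid. By Lemmas~\ref{lem:code}(i) and~\ref{lem:mixing}(i), these edges of $Y$ contribute at most $(d/4+2\sqrt d)\|\xi|_{Y^\circ}\|^2$. The sets $Y^\circ$ are disjoint, so the remainder has norm at most $d/4+4\sqrt d<d/2$.

These estimates hold for all $\theta$, which proves (i). If $\chi=1$, then $c=1$ for every lit copy, which proves (ii). If $\chi=(-1)^{\varphi_n}$, then $c=-1$ for the copies of $X_n$. Fix one such copy. The set of $\theta$ for which it is lit is open, and it is non-empty by Proposition~\ref{prop:extension}. So this set has positive measure, which proves (iii).
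\end{proof}

The regular representation of $G$ is the direct integral of the representations induced from the characters of the central subgroup $R/N$. Hence the spectrum of $a$ in $\Cred(G)$ also lies in $\{-d,d\}\cup[-d/2,d/2]$.

\begin{definition}\label{def:projection}
Let $p\in\Cred(G)$ be the spectral projection of $a$ at the isolated point $-d$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $G$ be the finitely generated group of Definition~\ref{def:group}, and let $p\in\Cred(G)$ be the projection of Definition~\ref{def:projection}. Let $\mu$ be any exact, Morita compatible crossed-product functor for $G$. Then no non-zero multiple of $[p]$ lies in the image of $\KK_0(\Cst_\mu(G))\to\KK_0(\Cred(G))$.
\end{theorem}

\begin{proof}
Suppose that $l[p]$, with $l\ge1$, is the image of $[e]-[1_j]$. Here $e$ is a projection in $M_k(\Cst_\mu(G))$, and $1_j$ is a scalar projection of rank $j$. After adding trivial summands, we may assume that the image of $e$ in $M_k(\Cred(G))$ is Murray--von Neumann equivalent to $p^{\oplus l}\oplus1_j$. We first spread $e$ over a family of representations, and then compute its trace in two ways.

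\medskip\noindent\textbf{The family of projections:}
Choose a self-adjoint $x\in M_k(\C[E])$ with $\|x-e\|<1/8$ in $M_k(\Cst_\mu(G))$. In this algebra, the spectrum of $x$ lies within $1/8$ of $\{0,1\}$, so $\|x^2-x\|<1/4$. Let $h$ be the indicator function of $(1/2,\infty)$. Then $\|h(x)-e\|<1$, so $h(x)$ is equivalent to $e$. By Proposition~\ref{prop:semicont}, we can fix $n$ such that
\[
\|x^2-x\|_{M_k(\Cred(G_n))}<\tfrac14 .
\]

For $t\in\R$, the function $\e^{\ii t\alpha_n}$ is a connection with holonomy $\e^{\ii t\varphi_n}$. Let $\varrho_t$ be the corresponding representation on $\mathcal H$, and let $\mathcal A_t$ be the closure of $\varrho_t(\C[E])$. Let $\tau_t$ be the vector state of $\zeta$ on $\mathcal A_t$, extended to matrices by the unnormalised trace. The representation $\varrho_t$ factors through $G_n$, and it is induced from a character of the central subgroup $R/N_n$. So it extends to $\Cred(G_n)$, and $\|\varrho_t(x)^2-\varrho_t(x)\|<1/4$ for every real $t$. In particular, the spectrum of $\varrho_t(x)$ misses the circle $|z-1|=1/2$. We get projections
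\[
e_t=h(\varrho_t(x))=\frac1{2\pi\ii}\oint_{|z-1|=1/2}\bigl(z-\varrho_t(x)\bigr)\inverse\,\mathrm dz\in M_k(\mathcal A_t).
\]

All the representations $\varrho_t$ act on the same Hilbert space, and $\alpha_n$ is bounded. So for each $y\in M_k(\C[E])$, the map $t\mapsto\varrho_t(y)$ extends to an entire function with values in the bounded operators. Hence $t\mapsto e_t$ is real analytic in norm. The functionals $\tau_t$ are given by vectors which do not depend on $t$, so
\[
f(t)=\tau_t(e_t)
\]
is a real analytic function on $\R$.

\medskip\noindent\textbf{The trace at $t=\pi$:}
For $t=0$ and $t=\pi$, the holonomy is trivial on $N$, so $\varrho_t$ extends to $\Cred(G)$. For these two values, $e_t$ is therefore equivalent to $\varrho_t(p)^{\oplus l}\oplus1_j$ in $M_k(\mathcal A_t)$. Proposition~\ref{prop:gap}(iii) gives $\varrho_\pi(p)\ne0$. As $\tau_\pi$ is a faithful trace,
\[
f(\pi)=j+l\,\tau_\pi(\varrho_\pi(p))>j .
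\]

\medskip\noindent\textbf{The trace near $t=0$:}
Proposition~\ref{prop:gap}(ii) gives $\varrho_0(p)=0$. So there is $v\in M_k(\mathcal A_0)$ with $v^*v=e_0$ and $vv^*=1_j$. Choose $y\in M_k(\C[E])$ with $\varrho_0(y)$ so close to $v$ that the elements $v_t=1_j\varrho_t(y)e_t$ satisfy
\[
\|v_t^*v_t-e_t\|<1,\qquad\|v_tv_t^*-1_j\|<1
\]
at $t=0$. By norm continuity, these inequalities hold for all $t$ near $0$. For such $t$, the polar part of $v_t$ is a partial isometry in $M_k(\mathcal A_t)$ from $e_t$ to $1_j$. Hence $f(t)=j$ near $0$.

A real analytic function on $\R$ which is constant near $0$ is constant. This contradicts $f(\pi)>j$.
\end{proof}

\section{Examples}

Throughout this section, $G$ is the group of Theorem~\ref{thm:main}.

\begin{example}\label{ex:bgw}
Let $\mu$ be the smallest exact, Morita compatible functor of~\cite{BGW}. The quotient map $\Cst_{\mathrm{BGW}}(G)\to\Cred(G)$ is not surjective on $\KK_0$, even rationally. In particular, it is not an isomorphism. This answers the question of Baum, Guentner and Willett in the negative.
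\end{example}

\begin{example}
For every group there is a smallest exact crossed-product functor, and its group algebra is the reduced one~\cite{BEW2}. For $G$, Theorem~\ref{thm:main} shows that this functor is not Morita compatible. So it differs from the functor of Example~\ref{ex:bgw}, and it is not functorial for equivariant correspondences. Thus the gap pointed out in the erratum to~\cite{BEW2} cannot be filled.
\end{example}

\begin{example}
The full crossed product is exact and Morita compatible. So the map $\KK_0(\Cst(G))\to\KK_0(\Cred(G))$ is not surjective. The Baum--Connes assembly map factors through it, and therefore misses $[p]$. The reformulated assembly map takes values in $\KK_0(\Cst_{\mathrm{BGW}}(G))$, where no class lies over $[p]$. So the two conjectures differ already for trivial coefficients, and the passage to an exact functor removes this obstruction to surjectivity.
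\end{example}

\begin{example}
Let $A\ne0$ be a unital $G$-$\Cst$-algebra. For a $G$-$\Cst$-algebra $D$, complete the algebraic crossed product of $D$ inside the full crossed product $(D\otimes_{\max}A)\rtimes G$. This defines an exact, Morita compatible functor~\cite[Section~5]{BGW}. Its group algebra is the closure of $\C[G]$ in $A\rtimes G$, which differs from $\Cred(G)$ by Theorem~\ref{thm:main}. The closure of $\C[G]$ in $A\rtimes_{\mathrm r}G$ is $\Cred(G)$. Hence $A\rtimes G\to A\rtimes_{\mathrm r}G$ is not injective, whatever $A$ is. In particular, no action of $G$ on a non-empty compact space has equal full and reduced crossed products.
\end{example}

\begin{example}
The exact sequence in the proof of Proposition~\ref{prop:semicont} comes from groupoids. The groups $G_n$ and $G$ form an \'etale group bundle over $\N\cup\{\infty\}$, in which each $w\in E$ defines an open bisection. This bundle acts on $(\N\cup\{\infty\})\times G$ by right translations. Let $\mathcal K$ be the transformation groupoid, on which $G$ acts by left translations. Each fibre of $\mathcal K$ is transitive with cyclic isotropy, so $\mathcal K$ is amenable. Its $\Cst$-algebra is the algebra $C$ of that proof.

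The fibre over $\infty$ is the restriction of $\mathcal K$ to a closed invariant set. It is the pair groupoid of $G$, and the space $G$ is an equivariant equivalence between it and a point. Up to stabilisation, the proof uses exactness only for this restriction and Morita compatibility only for this equivalence. Both are topological correspondences in the sense of~\cite{Holkar1,Holkar2}. So the conclusion of Theorem~\ref{thm:main} holds for every crossed-product functor which respects the stabilised versions of these two correspondences of amenable \'etale groupoids.
\end{example}

\end{document}
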